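\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{\bf Ideals in group algebras\\ of simple locally finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an infinite simple locally finite group and let $K$ be a field. We give a necessary and sufficient condition for the augmentation ideal to be the only nonzero proper ideal of $KG$. This answers Kaplansky's question on simple augmentation ideals for locally finite groups. In characteristic zero the condition is that $G$ has no proper confined subgroup, as conjectured by A.~Zalesskii. In characteristic $\ell>0$ there are exactly two further sources of ideals: finitary representations of $G$, and natural modules of classical Kegel factors of characteristic $\ell$. The proof studies the local system of representations which an ideal defines on the finite subgroups of $G$.
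\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we determine when the group algebra of an infinite simple locally finite group has a nontrivial ideal.

\medskip
Let $G$ be an infinite group and $K$ a field. The algebra $KG$ always has three two-sided ideals: $0$, the augmentation ideal, and $KG$. We call all other ideals \emph{nontrivial}. I.~Kaplansky asked for which $G$ and $K$ there are no nontrivial ideals. Such a group must be simple. The first examples were found by K.~Bonvallet, B.~Hartley, D.~Passman and M.~Smith \cite{BHPS}. Simplicity is not sufficient, as the work of E.~Formanek and J.~Lawrence \cite{FL} on finitary permutations shows.

\medskip
For locally finite groups the problem was taken up by A.~Zalesskii, who described ideals by inductive systems of representations of finite subgroups; see the survey \cite{Z}. A subgroup $X\subset G$ is \emph{confined} if some finite subgroup of $G$ meets every conjugate of $X$ nontrivially. Zalesskii conjectured the following, see \cite{HZ}.

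\begin{quote}
\emph{If $G$ is an infinite simple locally finite group and $\operatorname{char}K=0$, then $KG$ has a nontrivial ideal if and only if $G$ has a proper confined subgroup.}
\end{quote}

Earlier work deals with particular classes of groups. Groups of Lie type and direct limits of finite alternating groups were treated by Hartley and Zalesskii \cite{Z}, \cite{HZ}. F.~Leinen and O.~Puglisi determined the confined subgroups of the finitary groups \cite{LP1} and studied ideals for groups of $1$-type \cite{LP2}. As far as we know, the conjecture has not been proved in general, and no general criterion was available in positive characteristic. One obstacle is that $G$ need not be a union of finite simple groups. Another is that estimates for ordinary characters do not apply to modular representations.

\medskip
We prove the conjecture (Theorem \ref{zero}) and settle the question over every other field (Theorem \ref{main}). If $\operatorname{char}K=\ell>0$, then $KG$ has a nontrivial ideal exactly in the following cases:
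\begin{itemize}
\item $G$ has a proper confined subgroup;
\item $G$ is finitary over a field of characteristic $\ell$;
\item $G$ is not linear, and has a Kegel cover with classical factors of characteristic $\ell$ on whose natural modules the elements of a fixed finite subgroup are linearly dependent.
\end{itemize}
Moreover, a group without proper confined subgroups has nontrivial ideals in at most one characteristic.

\medskip
Our approach has parallels with A.~Fadeev's classification \cite{F} of the primitive ideals of $U(\mathfrak o(\infty))$ and $U(\mathfrak{sp}(\infty))$, which develops ideas of I.~Penkov and A.~Petukhov \cite{PP1}, \cite{PP2}. There an ideal is replaced by a precoherent local system on a chain of finite-dimensional subalgebras. One nonzero element of the ideal imposes a bound on rank at all high levels. The modules of a high level are then restricted to a much lower level, where only finite-dimensional modules and modules of Shale--Weil type remain.

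In our setting, one element of the ideal imposes a linear dependence on all representations of the local system. We take an arbitrary irreducible representation of a very large finite subgroup and restrict it to a much smaller one. Clifford theory of primitive linear groups is the main tool. The counterparts of the Shale--Weil modules are the representations attached to finite Heisenberg groups, and this is where a bound on rank arises (Lemma \ref{classtwo}). We use the classification of finite simple groups throughout.

\medskip
Section \ref{s:pre} contains definitions and quoted results. In Section \ref{s:conf} we construct ideals from confined subgroups. Section \ref{s:loc} treats the local systems of nonlinear groups without proper confined subgroups. Section \ref{s:lie} treats linear groups and completes the proof of the conjecture. In Section \ref{s:main} we obtain the criterion in positive characteristic.

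\section{Preliminaries}\label{s:pre}

Throughout, $G$ is an infinite simple locally finite group and $K$ is a field of characteristic $\ell\geq0$. The letters $D,E,F$, possibly with indices, denote finite subgroups of $G$, unless another ambient group is indicated. A statement holds \emph{for large $E$} if it holds for all $E$ containing some fixed finite subgroup. If $\ell=0$, every finite group counts as an $\ell'$-group, and only the trivial group counts as an $\ell$-group. An orbit is \emph{regular} if its point stabilizers are trivial.

\subsection{Simple locally finite groups}

Here we collect some standard facts, see \cite{KW}, \cite{Ha}.

\begin{lemma}\label{basic}
Fix $D$. For large $E$, every normal subgroup of $E$ either contains $D$ or meets $D$ trivially. Moreover, $D$ lies in a finite perfect subgroup of $G$.
\end{lemma}

\begin{proof}
Each element of $D$ is a product of $G$-conjugates of any given nonidentity element of $D$, and large $E$ contain all the conjugating elements. For the second claim, take the union of the last terms of the derived series of all finite subgroups. This is a normal subgroup of $G$. It is nontrivial, because a locally solvable simple group is cyclic.
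\end{proof}

\begin{defn}
A \textup{Kegel cover} of $G$ is a family of epimorphisms $H\to S$, with $H$ a finite subgroup of $G$ and $S$ simple, such that every finite subgroup of $G$ lies in some $H$ and embeds into the corresponding $S$. The groups $S$ are the \textup{factors} of the cover.
\end{defn}

Kegel covers always exist. If a cover is split into finitely many parts, then one of the parts is a cover.

We call $G$ \emph{linear} if it has a faithful finite-dimensional representation over some field. We call $G$ \emph{finitary} over a field if it has a faithful representation over that field in which all operators $g-1$ have finite rank.

A finite simple classical group $S$ acts projectively on its natural module $W$. Odd-dimensional orthogonal groups in characteristic $2$ are regarded as symplectic groups. The \emph{support} of $s\in S$ is the codimension of the largest eigenspace, over the algebraic closure, of a lift of $s$ to $\GL(W)$.

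\begin{lemma}\label{support}
Suppose that $G$ has a Kegel cover with classical factors of characteristic $p$ in which some $g\neq1$ has bounded support. Then $G$ is finitary over a field of characteristic $p$. This field can be chosen finite if the fields of definition of the factors have bounded order.
\end{lemma}

\begin{proof}
Choose an ultrafilter on the cover which contains, for each $E$, the set of factors into which $E$ embeds. If $\dim W$ is bounded along it, take the ultraproduct of the modules $W\otimes W^*$.

Otherwise $\dim W\to\infty$. Every $h\in G$ is a product of conjugates of $g$, and hence has bounded support. So in almost all factors $h$ has a unique lift to $\GL(W)$ whose fixed space has codimension less than $\frac12\dim W$, and this codimension is bounded. By uniqueness, these lifts define a faithful finitary action on the ultraproduct of the spaces $W$.
\end{proof}

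\subsection{Results from the literature}

We use the standard structure theory of finite simple groups, including the solvability of outer automorphism groups and the Schur multipliers, as found in \cite{C}, \cite{GLS}. We also need the following results.

\begin{theorem}\label{quoted}\mbox{}
\begin{enumerate}
\item[\textup{(1)}] \textup{(Belyaev, Borovik, Hartley--Shute, Thomas; see \cite{Ha}.)} If $G$ is linear, then it is a simple group of Lie type over an infinite locally finite field.
\item[\textup{(2)}] \textup{(Mal'cev; see \cite{KW}.)} If $G$ is not linear, then for each $m$ some finite subgroup of $G$ has no faithful representation of degree at most $m$ over any field.
\item[\textup{(3)}] \textup{\cite{H}} If $G$ is finitary over a field of characteristic zero, then $G$ is an alternating group.
\item[\textup{(4)}] \textup{\cite{GS}} There is a constant $c_0$ with the following property. A finite simple group which is alternating of degree $n$, or of Lie type and untwisted rank $n$, is generated by at most $c_0n$ conjugates of any nonidentity element.
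\item[\textup{(5)}] \textup{\cite{Gl}, \cite[Theorem 1.2.1]{LST}} Let $S$ be a finite simple group of Lie type over $\mathbb F_q$, let $1\ne s\in S$, and let $\chi\neq1$ be an irreducible complex character. Then $|\chi(s)|/\chi(1)\leq c_1q^{-1/2}$ for an absolute constant $c_1$. If $S$ is classical and $s$ has support at least $m$, then $|\chi(s)|/\chi(1)\leq q^{-\sqrt m/481}$.
\item[\textup{(6)}] \textup{(Warning; see \cite[Chapter 6]{LN}.)} A system of homogeneous polynomials in $n$ variables over $\mathbb F_q$, whose degrees are positive and add up to $d$, has at least $q^{n-d}$ common zeros.
\end{enumerate}
\end{theorem}

\subsection{Ideals and precoherent local systems}

In this subsection we translate the existence of ideals into a condition on finite subgroups. A \emph{projective representation} of $E$ is a homomorphism $E\to\PGL(V)$ with $0<\dim V<\infty$. It is \emph{faithful} if it is injective. We write $\tilde e\in\GL(V)$ for a lift of the image of $e$, and $V^{ss}$ for the direct sum of the composition factors of $V$. Note that $E$ acts on $\GL(V)$ by conjugation.

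\begin{defn}
Let $F\subset E$. A linear or projective representation of $E$ is \textup{$F$-dependent} if the family of operators $(\tilde f)_{f\in F}$ is linearly dependent.
\end{defn}

\begin{lemma}\label{dep}
Let $V$ be $F$-dependent. Then $V^{ss}$, all subquotients of $V$, and all projective tensor factors of $V$ are $F$-dependent. If $F$ permutes the summands of a decomposition $V=\bigoplus_\omega V_\omega$ with all $V_\omega\ne0$, then it has no regular orbit on them.
\end{lemma}

\begin{proof}
A linear relation passes to subquotients and to $V^{ss}$. If operators $a_f$ are linearly independent and operators $b_f$ are nonzero, then the $a_f\otimes b_f$ are linearly independent. Finally, if $V_\omega$ has trivial stabilizer and $0\neq v\in V_\omega$, then the vectors $\tilde fv$ are linearly independent.
\end{proof}

Thus, for fixed $F$, the irreducible $F$-dependent representations of the groups $E\supset F$ are closed under taking composition factors of restrictions. In the terminology of \cite{F}, they form a precoherent local system. The next lemma is a version of Zalesskii's correspondence \cite{Z}.

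\begin{lemma}\label{crit}\mbox{}
\begin{enumerate}
\item[\textup{a)}] If $KG$ has a nontrivial ideal, then there is $F$ such that every $E\supset F$ has a faithful $F$-dependent projective representation over $\bar K$.
\item[\textup{b)}] Fix $F$ and $1\neq g\in G$. Suppose that every large $E$ has an $F$-dependent linear representation, over some field of characteristic $\ell$, in which $g$ acts nontrivially. Then $KG$ has a nontrivial ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $I$ be a nontrivial ideal, and choose $F$ with $I\cap KF\neq0$. The group $G$ acts nontrivially on $\bar K\otimes_K(KG/I)$. Since $G$ is simple and nonabelian, no nonidentity element acts as a scalar. Take a sufficiently large finite-dimensional $E$-submodule.

b) Let $k$ be the prime field, and let $k_1$ be a finite Galois extension of $k$ which splits $F$. We may assume that all the fields $K'$ involved contain $k_1$. The minimal ideals of the symmetric algebra $K'F$ are the annihilators of its maximal ideals. So they come from the finitely many minimal ideals of $k_1F$. Hence a single element $0\neq x\in k_1F$ annihilates the given representations for a cofinal family of subgroups $E$.

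It follows that the ideal $J$ of $k_1G$ generated by $x$ does not contain $g-1$. The algebra $k_1G$ is prime, since $G$ has no nontrivial finite normal subgroup (Connell's theorem, see \cite{P}). Therefore the Galois conjugates of $J$ have nonzero intersection, and $J\cap kG\neq0$ by descent. The ideal $K\otimes_k(J\cap kG)$ is nontrivial.
\end{proof}

\subsection{Confined subgroups}

\begin{defn}
A subgroup $X\subset G$ is \textup{confined} if some finite subgroup of $G$ has no regular orbit on $G/X$.
\end{defn}

Our first main result is Zalesskii's conjecture. Its proof is completed in Section \ref{s:lie}.

\begin{theorem}\label{zero}
Let $\operatorname{char}K=0$. Then $KG$ has a nontrivial ideal if and only if $G$ has a proper confined subgroup.
\end{theorem}

\section{Ideals attached to confined subgroups}\label{s:conf}

The goal of this section is the following proposition. The use of permutation modules for this purpose goes back to \cite{HZ}; we give a complete proof for all fields.

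\begin{prop}\label{conf}
If $G$ has a proper confined subgroup, then $KG$ has a nontrivial ideal for every field $K$.
\end{prop}

It is enough to find a $G$-set $\Omega$ with nontrivial action, and an element $0\neq x\in\mathbb ZG$ which annihilates $\mathbb Z[\Omega]$. Indeed, after division by the greatest common divisor of its coefficients, $x$ is nonzero in $KG$.

Let $b(H)$ be the largest degree of an irreducible complex character of a finite group $H$. We will use the following observation.
\begin{itemize}
\item[$(*)$] Some $0\neq x\in\mathbb ZH$ annihilates all permutation modules of $H$ whose orbits have fewer than $b(H)$ points.
\end{itemize}
Indeed, a central idempotent of $\mathbb CH$ annihilates them, and the linear conditions on $x$ are defined over $\mathbb Q$.

For a simple group $S$ of Lie type, the Steinberg character gives $b(S)\geq|S|^{1/3}$. Also $b(\Alt(n))^2\geq n!/2^{n+1}$, as $\Alt(n)$ has at most $2^n$ conjugacy classes. So, with $n$ as in Theorem \ref{quoted}(4),
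\begin{equation}\label{growth}
\frac{\log b(S)}{n}\to\infty\quad\text{as }|S|\to\infty.
\end{equation}

\subsection{Finitary groups}

\begin{lemma}\label{finitary}
If $G$ is finitary over a finite field, then $G$ has a proper confined subgroup, and $KG$ has a nontrivial ideal for every $K$.
\end{lemma}

\begin{proof}
Let $V$ be a faithful finitary $\mathbb F_qG$-module, let $g\neq1$, and put $d=\rk(g-1)$. Take a member $H\to S$ of a Kegel cover in which $g$ has nontrivial image and $|S|$ is large. By Theorem \ref{quoted}(4), at most $c_0n$ conjugates of $g$ generate a subgroup $E\subset H$ which maps onto $S$.

Each $E$-orbit in $V$ lies in a coset of $[V,E]$, so it has at most $q^{c_0nd}$ points. By (\ref{growth}), this is less than $b(S)\leq b(E)$. By $(*)$, a nonzero element of $\mathbb ZE$ annihilates $\mathbb Z[V]$. This gives the ideal. It also shows that $E$ has no regular orbit on $V$, so the stabilizer of a vector moved by $G$ is a proper confined subgroup.
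\end{proof}

\subsection{Actions of finite simple groups without regular orbits}

\begin{lemma}\label{alt}
Let $F\subset\Alt(n)$ have order $c$, put $m=2c^2(c+1)$, and let $n\geq m+2$. If a subgroup $Y\subset\Alt(n)$ meets every conjugate of $F$ nontrivially, then its index is at most $m^n$.
\end{lemma}

\begin{proof}
For each $1\neq f\in F$ choose a point $a_f$ moved by $f$. Let $A$ be a set of $2c$ points containing all $a_f$ and $f(a_f)$. Choose disjoint sets $A_1,\dots,A_c$ of size $2c$ such that all their points lie in distinct $F$-orbits, none of which meets $A$. Let $\sigma_i$ be a product of $2c$ transpositions which interchanges $A$ and $A_i$. The union $B$ of the $F$-orbits meeting $A\cup A_1\cup\dots\cup A_c$ has at most $m$ points.

For $f\neq1$, the permutations $f_i=\sigma_if\sigma_i$ agree outside $B$. They are pairwise distinct: $f_i$ moves the point $\sigma_i(a_f)$ out of its $F$-orbit, while $f_j$ does not for $j\ne i$. Any conjugate of $Y$ meets each of the $c$ groups $\sigma_iF\sigma_i$ nontrivially. Hence it contains $f_i$ and $f_j$ for some $f\neq1$ and $i\neq j$, and so it contains a nonidentity element supported in $B$. Consequently, every set of $m$ points supports a nonidentity element of $Y$.

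For a nonempty set of points $\Delta$, let $Y_\Delta$ be the group of elements of $Y$ supported in $\Delta$. It has fewer than $m$ orbits on $\Delta$, since $m$ points from distinct orbits would support no nonidentity element. So $|Y_\Delta:Y_{\Delta\setminus\{\delta\}}|\geq|\Delta|/m$ for some $\delta\in\Delta$. Removing points one at a time, we get $|Y|\geq n!/m^n$.
\end{proof}

\begin{lemma}\label{fpr}
Let $S$ be a finite simple group of Lie type over $\mathbb F_q$. Suppose that $F\subset S$ has no regular orbit on some set on which $S$ acts nontrivially. Then $q$ is bounded in terms of $|F|$. If $S$ is classical, then the support of some $1\neq f\in F$ is also bounded in terms of $|F|$.
\end{lemma}

\begin{proof}
Take a nontrivial $S$-orbit $\Sigma$. We may assume that $|\Sigma|\geq2|F|$, as otherwise $|S|$ is bounded. Some $f\neq1$ fixes at least $|\Sigma|/|F|$ points. The permutation character contains the trivial character once. Hence one of its nontrivial constituents satisfies $|\chi(f)|/\chi(1)\geq1/(2|F|)$. Now apply Theorem \ref{quoted}(5).
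\end{proof}

\begin{proof}[Proof of Proposition \ref{conf}]
Let $F$ have no regular orbit on $\Omega=G/X$, where $X\neq G$. By Lemma \ref{finitary}, we may assume that $G$ is not finitary over a finite field. Choose a Kegel cover such that $F$ embeds into all factors, and the factors are all alternating or all of Lie type.

We claim that, for some member $H\to S$, an element $0\neq x\in\mathbb ZS$ annihilates all permutation modules of $S$ without a regular $F$-orbit. In the alternating case this follows from Lemma \ref{alt}, (\ref{growth}) and $(*)$.

In the Lie case, suppose that every factor has a nontrivial action without a regular $F$-orbit. By Lemma \ref{fpr}, we can pass to a subcover with classical factors over one finite field, in which a fixed $f\neq1$ has bounded support. By Lemma \ref{support}, this contradicts our assumption. So for some factor all such actions are trivial, and we take $x=s-1$ with $1\neq s\in S$.

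Let $M$ be the kernel of $H\to S$, and let $x'\in\mathbb ZH$ lift $x$. The element $\sum_{h\in M}h$ maps $\mathbb Z[\Omega]$ into the span of the sums of $M$-orbits. This span is the permutation module of $S$ on $M\backslash\Omega$, where $F$ has no regular orbit. Therefore the nonzero element $x'\sum_{h\in M}h$ annihilates $\mathbb Z[\Omega]$.
\end{proof}

\section{Local systems for groups without confined subgroups}\label{s:loc}

In this section $K$ is algebraically closed, $F$ is fixed, and \emph{$G$ has no proper confined subgroup}.

\begin{defn}
A finite group $N$ is \textup{$\ell$-classical} if it is perfect and $N/O_\ell(N)$ is a central extension of a direct product of finite simple classical groups of characteristic $\ell$.
\end{defn}

Subgroups of this shape appear in U.~Meierfrankenfeld's work \cite{M} on groups of $p$-type. Our goal is the following proposition.

\begin{prop}\label{structure}
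Suppose that $G$ is not linear, and that every $E\supset F$ has a faithful $F$-dependent projective representation over $K$. Then $\ell>0$. Moreover, if $D\supset F$ is nontrivial and perfect, then the normal closure of $D$ in $E$ is $\ell$-classical for large $E$.
\end{prop}

The hypotheses of the lemmas below are preserved by restriction. So in each proof it suffices to find one suitable $E$.

\subsection{Imprimitivity and bounded rank}

\begin{lemma}\label{perm}
Fix $D$ and $D'$. For large $E$, the group $D$ acts trivially on every $E$-set on which $D'$ has no regular orbit.
\end{lemma}

\begin{proof}
Suppose not. Then there is $g\in D$ such that a cofinal family of groups $E$ have subgroups $X_E$ which omit $g$ and meet all $E$-conjugates of $D'$ nontrivially. Take a cluster point of the net $(X_E)$ in the compact space $\{0,1\}^G$. It is a subgroup which omits $g$ and meets all $G$-conjugates of $D'$ nontrivially. This is a proper confined subgroup.
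\end{proof}

\begin{lemma}\label{abelian}
Fix $D$. For large $E$, the following holds in every $F$-dependent projective representation $V$ of $E$.
\begin{enumerate}
\item[\textup{a)}] If $E$ permutes the summands of a direct sum decomposition of $V$, then $D$ stabilizes each of them.
\item[\textup{b)}] $D$ centralizes every finite abelian $\ell'$-subgroup of $\GL(V)$ normalized by $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) follows from Lemmas \ref{dep} and \ref{perm}. For b), apply a) to the eigenspaces of the abelian subgroup.
\end{proof}

\begin{lemma}\label{rank}
Fix $g\in G$ and an integer $d$. For large $E$ the following holds. If $r$ is a prime and $W$ is an $\mathbb F_rE$-module with $\rk_W(g-1)\leq d$, then $g$ acts trivially on $W$.
\end{lemma}

\begin{proof}
Otherwise an ultraproduct of counterexamples is a $G$-module on which $0<\rk(g-1)\leq d$. As $G$ is simple, this module is faithful and finitary. Its field is an ultraproduct of finite prime fields, so it is finite or has characteristic zero. In the second case $G$ is alternating by Theorem \ref{quoted}(3), hence finitary over $\mathbb F_2$. In both cases Lemma \ref{finitary} gives a proper confined subgroup.
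\end{proof}

\subsection{Nilpotent and quasisimple subgroups}

We now extend Lemma \ref{abelian}b) to the constituents of the generalized Fitting subgroup of a primitive linear group.

\begin{lemma}\label{classtwo}
Fix $D$. For large $E$, the following holds in every $F$-dependent projective representation $V$ of $E$. If $r\neq\ell$ is a prime and $Q\subset\GL(V)$ is a finite $r$-group of class at most two normalized by $E$, then $D$ centralizes $Q$.
\end{lemma}

\begin{proof}
We may assume that $D$ is perfect and contains $F$. Choose $D\subset E_1\subset E_2\subset E$ as follows:
\begin{itemize}
\item $E_1$ satisfies Lemma \ref{abelian} for $D$;
\item $E_2$ satisfies Lemma \ref{rank} for all $g\in D$ and $d=2|E_1|$;
\item $E$ satisfies Lemma \ref{abelian} with $E_2$ in place of $D$.
\end{itemize}
The $Q$-module $V$ is semisimple, and $E_2$ stabilizes each homogeneous component. It suffices to treat each component separately. So we replace $V$ by a component, which is an $F$-dependent representation of $E_2$, and $Q$ by its image. Then $Z(Q)$ consists of scalars.

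Let $W$ be the group of elements of order dividing $r$ in the abelian group $Q/Z(Q)$. It is an $\mathbb F_rE_2$-module, and the commutator defines an invariant alternating $\mathbb F_r$-bilinear form on it. Suppose that $w\in W$ satisfies
\begin{equation}\label{iso}
(w,ew)=0\quad\text{for all }e\in E_1.
\end{equation}
Then the preimage in $Q$ of the span of $E_1w$ is abelian and normalized by $E_1$. By the choice of $E_1$, the group $D$ centralizes this preimage, and so fixes $w$.

By Theorem \ref{quoted}(6), the system (\ref{iso}) has at least $r^{\dim W-2|E_1|}$ solutions. Hence
$$\rk_W(g-1)\leq2|E_1|\quad\text{for all }g\in D.$$
By the choice of $E_2$, the group $D$ acts trivially on $W$.

An automorphism of $Q$ of order prime to $r$ which is trivial on $W$ is trivial on $Q/Z(Q)$. If it is also trivial on $Z(Q)$, it is the identity. So $D$ acts on $Q$ through an $r$-group. Being perfect, it acts trivially.
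\end{proof}

\begin{lemma}\label{quasi}
Suppose that $G$ is not linear, and fix $D$. For large $E$, the following holds in every $F$-dependent projective representation $V$ of $E$. If $L\subset\GL(V)$ is a finite quasisimple group normalized by $E$, then either $D$ centralizes $L$, or $L/Z(L)$ is classical of characteristic $\ell$.
\end{lemma}

\begin{proof}
We may assume that $D\supset F$ is nontrivial and perfect. Choose $D\subset E_1\subset E_2\subset E_3\subset E$ as follows:
\begin{itemize}
\item $E_1$ satisfies Lemma \ref{classtwo} for $D$, and $|E_2:E_1|\geq5$;
\item $E_3$ satisfies Lemma \ref{perm} for $D$ and $D'=E_2$, and has no faithful representation of degree at most $m$, where $m$ is large in terms of $|E_1|$;
\item $E$ is perfect, and each of its normal subgroups contains $E_3$ or meets it trivially.
\end{itemize}
This is possible by Theorem \ref{quoted}(2) and Lemma \ref{basic}.

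Put $S=L/Z(L)$. Since $E$ is perfect and $\operatorname{Out}(S)$ is solvable, conjugation gives a homomorphism $E\to S$. Suppose that $D$ does not centralize $L$. Then it acts nontrivially on $S$, so $E_3$ embeds into $S$. Sporadic groups and groups of Lie type of bounded rank have faithful representations of bounded degree. Hence $S$ is alternating of degree $n$, or classical with natural module of dimension $n$, where $n$ is large in terms of $|E_1|$.

Let $S=\Alt(n)$. By the choice of $E_3$, the group $E_2$ has a regular orbit on the $n$ points, so $E_1$ has at least five. Take $r\in\{3,5\}$ with $r\neq\ell$, and an $r$-cycle whose points lie in $r$ distinct regular $E_1$-orbits. Its $E_1$-conjugates have disjoint supports. They generate an abelian $r$-group $Q$ which is normalized by $E_1$ and not centralized by $D$. Since $|Z(L)|\leq2$, the group $Q$ lifts uniquely to an $r$-subgroup of $L$. This contradicts the choice of $E_1$.

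Let $S$ be classical over $\mathbb F_q$, of characteristic $p\neq\ell$. Consider the conditions that a vector $w$ of the natural module be singular and satisfy $(w,\tilde ew)=0$ for all $e\in E_1$. In the linear case we use the zero form. These conditions amount to at most $2|E_1|+1$ quadratic equations over $\mathbb F_q$, so they have a solution $w\neq0$. The vectors $\tilde ew$ span an $E_1$-invariant totally singular subspace of dimension at most $|E_1|$.

The stabilizer $P\supset E_1$ of this subspace is a maximal parabolic subgroup of $S$. The group $Q=O_p(P)$ has class at most two, and $C_P(Q)\subset Q$ \cite[Section 2.6]{GLS}. So the nontrivial perfect group $D$ does not centralize $Q$. As $n$ is large, $|Z(L)|$ is prime to $p$, and $Q$ lifts uniquely to a $p$-subgroup of $L$. This again contradicts the choice of $E_1$.
\end{proof}

\subsection{Restriction of irreducible representations}

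\begin{lemma}\label{irr}
Suppose that $G$ is not linear, and let $D\supset F$ be nontrivial and perfect. Let $E$ be large, and let $N$ be the normal closure of $D$ in $E$. Then every irreducible $F$-dependent projective representation $V$ of $E$ is a direct sum of $N$-invariant subspaces $V_\omega$ with the following property: the image of $N$ in each $\PGL(V_\omega)$ is a direct product, possibly empty, of simple classical groups of characteristic $\ell$.
\end{lemma}

\begin{proof}
Choose $E_1\supset D$ satisfying Lemmas \ref{abelian}, \ref{classtwo} and \ref{quasi} for $D$. By Lemma \ref{perm}, choose $E_2\supset E_1$ such that $E_1$ acts trivially on every $E_2$-set on which it has no regular orbit. Let $E$ be large enough for Lemma \ref{abelian} to hold with $E_2$ in place of $D$.

Take a decomposition $V=\bigoplus V_\omega$ permuted by $E$ with the largest possible number of nonzero summands. The stabilizer $E_\omega$ of $V_\omega$ acts on it irreducibly and primitively. Every $E_\omega$ contains $E_2$, and hence also $N$.

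Fix $\omega$, and let $\Gamma\subset\SL(V_\omega)$ be the preimage of the image of $E_\omega$. This is a finite primitive irreducible linear group. By Clifford's theorem, $O_\ell(\Gamma)=1$ and every abelian normal subgroup of $\Gamma$ is scalar. It follows that each $O_r(\Gamma)$ has class at most two. Indeed, in a group of class $c\geq3$ the term $\gamma_{c-1}$ of the lower central series is abelian and noncentral. By Lemma \ref{classtwo}, $D$ centralizes the Fitting subgroup of $\Gamma$.

The group $E_2$ permutes the components of $\Gamma$, that is, its subnormal quasisimple subgroups. Suppose that a component $L$ lies in a regular $E_1$-orbit, and take a noncentral $\ell'$-element of $L$. Its $E_1$-conjugates lie in distinct components, so they are distinct and commute. This contradicts Lemma \ref{abelian}b). By the choice of $E_2$, the group $E_1$ therefore normalizes every component.

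The perfect group $D$ acts on each component by inner automorphisms. Let $\Lambda$ be the product of the components which are classical of characteristic $\ell$ modulo their centres. By Lemma \ref{quasi}, $D$ centralizes all other components. The centralizer in $\Gamma$ of the generalized Fitting subgroup is an abelian normal subgroup, hence scalar. Thus the image of $D$ in $\PGL(V_\omega)$ lies in the image $\bar\Lambda$ of $\Lambda$.

This holds for every $\omega$, so it holds for every $E$-conjugate of $D$ as well. Therefore the image of $N$ lies in $\bar\Lambda$. It is normal there, because $N$ is normal in $E_\omega$. Since $\bar\Lambda$ is a direct product of nonabelian simple groups, the image of $N$ is a product of some of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
Let $E$ and $N$ be as in Lemma \ref{irr}, and let $V$ be a faithful $F$-dependent projective representation of $E$. Applying the lemma to all composition factors, we obtain a decomposition $V^{ss}=\bigoplus V_\omega$.

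Let $R$ be the kernel of $N\to\prod\PGL(V_\omega)$. Then $N/R$ is a subdirect product of simple classical groups of characteristic $\ell$, hence a direct product of such groups. The lifts of elements of $R$ act by scalars on each $V_\omega$. So $[R,N]$ lies in the kernel of $N\to\PGL(V^{ss})$. As $V$ is faithful, this kernel is an $\ell$-group.

Finally, $N$ is generated by perfect subgroups, so it is perfect. Thus $N$ is $\ell$-classical. If $\ell=0$, this forces $N=1$, which is absurd.
\end{proof}

\section{Groups of Lie type in nondefining characteristic}\label{s:lie}

The proof of Lemma \ref{quasi} does not apply to linear groups, whose large finite subgroups lie in no proper parabolic subgroup. In this section we show instead that their local systems always contain imprimitive representations. This gives the following proposition, which is known for $\ell=0$ \cite{Z}.

\begin{prop}\label{lie}
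Let $G$ be a simple group of Lie type over an infinite locally finite field $k$ of characteristic $p\neq\ell$. Then $KG$ has no nontrivial ideal.
\end{prop}

We may assume that $K$ is algebraically closed.

\subsection{Fixed vectors of unipotent subgroups}

We first recall the structure of $G$; see \cite[Chapters 5, 13]{C} and \cite[Sections 2.3, 2.4]{GLS}. The group $G$ is the union of a chain of finite simple groups $S_j$ of the same Lie type. They have compatible split $BN$-pairs, with Borel subgroups $U_jT_j$ and a common Weyl group $\mathcal W$. Put $U=\bigcup U_j$, $T=\bigcup T_j$ and $B=UT$.

The root subgroups give a finite series of $U$ whose terms are normal in $B$. Each factor is the additive group of an infinite locally finite field. The group $T$ acts on it by multiplications, and these include all nonzero $d$th powers for some $d\geq1$. The lowest nontrivial term $Z$ can be chosen central in $U$, with $T$ acting on $Z$ through the highest root $\alpha$ of the ambient algebraic group. The stabilizer of $\alpha$ in $\mathcal W$ is a proper standard parabolic subgroup $\mathcal W_J$.

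For $w\in\mathcal W\setminus\mathcal W_J$, put $\beta_w(t)=\alpha(t)/(w\alpha)(t)$. We claim that
\begin{equation}\label{beta}
\text{the $\ell'$-part of $\beta_w(T)$ is infinite.}
\end{equation}
By Zsigmondy's theorem, it is enough to see that $\beta_w(T)$ contains all nonzero $e$th powers of an infinite locally finite field, for some $e\neq0$. For Chevalley and Steinberg groups, we have $\beta_w(\alpha^\vee(x))=x^e$ with $e=2-\langle w\alpha,\alpha^\vee\rangle>0$. For Suzuki and Ree groups, let $\tau$ be the automorphism of $k$ whose square is the Frobenius map. On one of the standard one-parameter subgroups generating $T$, the map $\beta_w$ has the form $x\mapsto x^{a+b\tau}$ with $(a,b)\neq(0,0)$. Substituting $x=y^{a-b\tau}$, we get $e=a^2-pb^2\neq0$.

\begin{lemma}\label{fixed}
For every finite subgroup $Y\subset U$ there is a finite group $B_0$, with $Y\subset B_0\subset B$, such that every nonzero $KB_0$-module has a nonzero $Y$-fixed vector. The same holds modulo any term of the above series.
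\end{lemma}

\begin{proof}
We use induction on the length of the series. Let $A$ be its lowest nontrivial term. By induction, there is a finite group $B_1\supset Y$ whose image in $B/A$ has the required property for the image of $Y$. Put $A_1=A\cap B_1$.

Regard $A$ as a field, and choose a finite subfield $A_2\supset A_1$ of degree greater than $d|A_1|$ over $\mathbb F_p$. For each $x\in A_2^\times$ choose $t_x\in T$ acting on $A$ as $x^d$. Let $B_0$ be generated by $B_1$, $A_2$ and all $t_x$.

A nonzero $KB_0$-module $M$ contains an eigenvector for $A_2$, with some character $\chi$. The conditions $\chi(x^da)=1$ for $a\in A_1$ are $|A_1|$ homogeneous equations of degree $d$ over $\mathbb F_p$ on $x\in A_2$. They have a solution $x\neq0$. So our eigenvector is fixed by $t_xA_1t_x^{-1}$, and hence $M^{A_1}\neq0$. This space is a module for $B_1/A_1$, so it contains a nonzero $Y$-fixed vector.
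\end{proof}

Let $C_j$ be the $\ell'$-part of $T_j$.

\begin{lemma}\label{theta}
Let $M$ be a $KG$-module on which $G$ acts nontrivially. For large $j$, the space $M^{U_j}$ contains a character $\theta$ of $C_j$ whose stabilizer in $\mathcal W$ lies in $\mathcal W_J$.
\end{lemma}

\begin{proof}
Choose a finite group $B_1\supset U_jT_j$ whose image in $B/Z$ satisfies Lemma \ref{fixed} for the image of $U_j$. Put $Z_1=Z\cap B_1$.

The $B$-module $M/M^Z$ is nonzero, so by Lemma \ref{fixed} it has a nonzero $Z_1$-fixed vector. Since $p\neq\ell$, we obtain $M^{Z_1}\neq M^Z$. Hence there is a finite $B_1$-invariant group $Z_2$, with $Z_1\subset Z_2\subset Z$, and a nontrivial character $\chi$ of $Z_2/Z_1$ whose eigenspace $M_\chi$ is nonzero.

The sum of the $B_1$-translates of $M_\chi$ is a module for $B_1/Z_1$, so it contains a nonzero $U_j$-fixed vector. The group $U_j$ preserves each translate. After replacing $\chi$ by a conjugate, we may thus assume that $M_\chi^{U_j}\neq0$.

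Let $C'=C_j\cap\ker\alpha$, and let $v\in M_\chi^{U_j}$ be an eigenvector for $C'$, with character $\theta_0$. If $t\in C_j\setminus C'$, then multiplication by $\alpha(t)-1$ is bijective on $Z_2$, so $t$ moves $\chi$. Therefore $v$ generates the $C_j$-module $\Ind_{C'}^{C_j}\theta_0$. Thus all extensions of $\theta_0$ to $C_j$ occur in $M^{U_j}$.

Suppose that two extensions are fixed by some $w\notin\mathcal W_J$. Their ratio is $\mu\circ\alpha$, where $\mu$ is a character of $\alpha(C_j)$ which is trivial on $\beta_w(C_j)$. So the proportion of extensions fixed by $w$ is at most $1/|\beta_w(C_j)|$. By (\ref{beta}), this is less than $1/|\mathcal W|$ for large $j$. Hence some extension is fixed by no $w\notin\mathcal W_J$.
\end{proof}

\subsection{Imprimitive composition factors}

\begin{proof}[Proof of Proposition \ref{lie}]
Suppose that $I$ is a nontrivial ideal. Choose $F$ with $I\cap KF\neq0$, and put $M=KG/I$. Let $j$ be large, and let $P$ be the standard parabolic subgroup of $S=S_j$ which corresponds to $\mathcal W_J$. By Lemma \ref{fpr}, $F$ has a regular orbit on $S/P$.

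Take $\theta$ as in Lemma \ref{theta} and inflate it to the $\ell'$-group $U_jC_j$. Let $e\in KS$ be the corresponding idempotent. Then $M$ has a simple $KS$-subquotient $X$ with $eX\neq0$, and $X$ is $F$-dependent. We show, by a standard argument of Harish-Chandra theory, that $X$ is induced from $P$. This will contradict Lemma \ref{dep}.

By the Bruhat decomposition and the choice of $\theta$, we have $ese=0$ for all $s\in S\setminus P$. In particular, $eKSe=eKPe$. Let $Y$ be the simple $KP$-module for which $eY\simeq eX$ over this algebra. Since $Y=KP\cdot eY$, we get $e\Ind_P^SY\simeq eY$. So exactly one composition factor of $\Ind_P^SY$ is not annihilated by $e$, and it is isomorphic to $X$.

By Frobenius reciprocity, $e$ annihilates no simple submodule and no simple quotient of $\Ind_P^SY$. Thus the socle and the head are both simple and isomorphic to $X$. As $X$ occurs only once, $\Ind_P^SY\simeq X$.
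\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
One implication is Proposition \ref{conf}. Conversely, let $KG$ have a nontrivial ideal. By Theorem \ref{quoted}(1) and Proposition \ref{lie}, $G$ is not linear. If $G$ had no proper confined subgroup, then Lemma \ref{crit}a) and Proposition \ref{structure} would give $\ell>0$.
\end{proof}

\section{The criterion in positive characteristic}\label{s:main}

Here we prove our second main result.

\begin{theorem}\label{main}
Let $\operatorname{char}K=\ell>0$. Then $KG$ has a nontrivial ideal if and only if at least one of the following conditions holds.
\begin{enumerate}
\item[\textup{a)}] $G$ has a proper confined subgroup.
\item[\textup{b)}] $G$ is finitary over a field of characteristic $\ell$.
\item[\textup{c)}] $G$ is not linear, and has a finite subgroup $F$ and a Kegel cover whose factors are classical groups of characteristic $\ell$ with $F$-dependent natural modules.
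\end{enumerate}
\end{theorem}

For example, the union of the groups $\SL_{2^n}(2)$ under the embeddings $x\mapsto\operatorname{diag}(x,x)$ satisfies c) for $\ell=2$, with $F=\SL_4(2)$.

In the lemmas of the next two subsections, $K$ is algebraically closed of characteristic $\ell>0$.

\subsection{Dependent representations of classical groups}

Let $S$ be a finite simple classical group over $\mathbb F_q$, of characteristic $\ell$. Let $W$ be its natural module with scalars extended to $K$, and put $n=\dim W$. In the linear and unitary cases we equip $W$ with the zero form. Let $\mathbf S$ be the corresponding simply connected algebraic group. By Steinberg's theorem \cite[Section 2.8]{GLS}, for large $n$ every irreducible projective representation of $S$ over $K$ comes from a simple rational $\mathbf S$-module.

\begin{lemma}\label{natural}
Let $F\subset F'\subset S$, where $|F'|$ is sufficiently large in terms of $c=|F|$. If $S$ has a nontrivial irreducible $F$-dependent projective representation $X$, then $W$ is $F'$-dependent.
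\end{lemma}

\begin{proof}
Suppose that $W$ is not $F'$-dependent. Then the lifts of $F$ and $F'$ span twisted group algebras $\mathcal A\subset\mathcal A'\subset\operatorname{End}(W)$. In particular, $n$ is large. The algebra $\mathcal A'$ is self-injective and acts faithfully. So $W$ contains the direct sum $\Pi$ of its indecomposable projective modules, each taken once.

The module $\Pi$ is projective over $\mathcal A$. For a simple $\mathcal A$-module $\sigma$, the number $\dim\Hom_{\mathcal A}(\Pi,\sigma)$ is the length of the $\mathcal A'$-module coinduced from $\sigma$. Simple $\mathcal A'$-modules have dimension at most $|F'|^{1/2}$, so this length is at least $c^{-1}|F'|^{1/2}\dim\sigma$. Hence $W$ contains a free $\mathcal A$-module of rank $3c+3$.

In the $K$-span of a set of free generators, we choose linearly independent singular vectors $a,b$ with
$$(a,\tilde fa)=(a,\tilde fb)=(b,\tilde fb)=0\quad\text{for all }f\in F.$$
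This is possible, since there are $c+1$ homogeneous equations on $a$, and then $2c+1$ on $b$. The $2c$ vectors $\tilde fa,\tilde fb$ form a basis of a totally singular subspace $A$. The group $F$ permutes their lines with two regular orbits.

Let $\mathbf P$ be the stabilizer of $A$ in $\mathbf S$. It contains the lifts of $F$. Let $X'$ be the semisimplification of $X$ as a $\mathbf P$-module; it is $F$-dependent. The reductive quotient of $\mathbf P$ acts on $X'$, and its normal subgroup $\SL(A)$ acts nontrivially. The group $F$ normalizes the diagonal torus of $\SL(A)$, so it permutes the weight spaces of this torus in $X'$.

The weights are $2c$-tuples of integers modulo constant tuples. They form a set which is invariant under all permutations of coordinates and contains a nonconstant tuple. Some value occurs at most $c$ times in this tuple. Rearrange the tuple so that this value occurs exactly once on the first $F$-orbit. The resulting weight has trivial stabilizer in $F$, contrary to Lemma \ref{dep}.
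\end{proof}

\begin{lemma}\label{small}
Let $F\subset S$ have order $c>1$, and suppose that all its nonidentity elements have support at least $s$, where $s$ is sufficiently large in terms of $c$. Then every irreducible $F$-dependent projective representation $X$ of $S$ has dimension at most $q^{2cn}$.
\end{lemma}

\begin{proof}
We first choose vectors $w_f\in W$, for $1\neq f\in F$, such that all the $w_f$ and $\tilde fw_f$ together form a basis of a totally singular subspace. Let $A$ be the span of the vectors chosen so far, so that $\dim A\leq2c$. The next vector $w$ has to satisfy at most $4c$ linear and two quadratic homogeneous equations. The vectors $w$ for which $w,\tilde fw$ are dependent modulo $A$ lie in a variety of dimension at most $n-s+2c+1$. So a suitable $w$ exists if $s>6c+3$.

Next we choose a standard basis of $W$, and with it a torus and a Borel subgroup of $\mathbf S$.
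\begin{itemize}
\item In type $A$, the $w_f$ are the first $c-1$ basis vectors and the $\tilde fw_f$ are the last $c-1$. We call a node $i$ of the Dynkin diagram \emph{inner} if $c\leq i\leq n-c$.
\item In types $B,C,D$, the basis consists of hyperbolic pairs $e_i,e_{-i}$, and possibly one more vector. The $w_f$ are among $e_1,\dots,e_c$, and the $\tilde fw_f$ are among $e_{-c-1},\dots,e_{-2c}$. We call all nodes $i\geq c$ inner.
\end{itemize}
The $i$th maximal parabolic subgroup is the stabilizer of a coordinate subspace. If $i$ is inner, this subspace contains $w_f$ but not $\tilde fw_f$. So the corresponding principal minor of $\tilde f$ has a zero column. This minor is a power of the highest matrix coefficient $\Delta_i$ of the $i$th fundamental representation. Thus $\Delta_i$ vanishes on the lifts of all $f\neq1$.

Let $v\in X$ be a highest vector, and let $(\lambda_i)$ be the coordinates of its weight. For $x\in\mathbf S$, the coefficient of $v$ in $xv$ equals $\prod\Delta_i(x)^{\lambda_i}$, as one checks on the big cell. Suppose that $\lambda_i\neq0$ for an inner node $i$. Then this coefficient vanishes for all $f\neq1$, but not for $f=1$. A linear relation between the operators $\tilde f$ on $X$ can be translated so that the identity occurs in it, and we get a contradiction.

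Hence $\lambda_i=0$ for all inner nodes. These nodes define a parabolic subgroup of $S$, which therefore stabilizes a line in $X$. This subgroup is the stabilizer of a flag determined by at most $c$ vectors of the natural module, and in the linear case also $c$ covectors. Its index is thus at most $q^{2cn}$, and the index bounds $\dim X$.
\end{proof}

\subsection{Representations of $\ell$-classical groups}

Let $N$ be $\ell$-classical, and let $S$ be one of its simple quotients. Every projective representation $V$ of $N$ lifts to a linear representation of the universal central extension $\hat N$. The group $\hat N/O_\ell(\hat N)$ acts on $V^{ss}$ and is a central product of quasisimple groups. Let $L$ be the one which covers $S$. We call the simple $L$-submodules of $V^{ss}$, regarded as projective representations of $S$, the \emph{$S$-constituents} of $V$.

\begin{lemma}\label{const}\mbox{}
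\begin{enumerate}
\item[\textup{a)}] If $V$ is $F$-dependent, then so are its $S$-constituents. If $V$ is faithful, then one of them is nontrivial.
\item[\textup{b)}] For every $D$ there is $E\supset D$ such that $D$ embeds into a simple quotient of each $\ell$-classical group $N\supset E$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) A simple module of a central product is a tensor product of simple modules of the factors. So the first claim follows from Lemma \ref{dep}. For the second, recall that the kernel of $N\to\PGL(V^{ss})$ is an $\ell$-group.

b) We may assume that $D$ is nontrivial and perfect. Take $E$ from Lemma \ref{basic}. The intersection of the kernels of the simple quotients of $N$ is solvable. So one of these kernels does not contain $D$, and therefore meets $D$ trivially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $KG$ has a nontrivial ideal and that a) fails. If $G$ is linear, then b) holds by Theorem \ref{quoted}(1) and Proposition \ref{lie}. Let $G$ be nonlinear, and take $F$ from Lemma \ref{crit}a). By Proposition \ref{structure} and Lemma \ref{const}b), the $\ell$-classical subgroups of $G$ and their simple quotients form a Kegel cover.

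Fix $F'\supset F$ large enough for Lemma \ref{natural}, and keep only the factors into which $F'$ embeds. By Lemma \ref{const}a), each of them has a nontrivial irreducible $F$-dependent projective representation. So its natural module is $F'$-dependent, and c) holds.

We turn to the converse. Condition a) is sufficient by Proposition \ref{conf}.

Assume b). Let $V$ be a faithful finitary module, let $g\neq1$, and put $d=\rk(g-1)$. For each $m$, some $m$ conjugates of $g$ generate a group $F$ of order at least $2^m$. All operators $f-1$ with $f\in F$ belong to $\Hom(V/V^F,[V,F])$, which has dimension at most $(md)^2$. So $V$ is $F$-dependent for large $m$, and Lemma \ref{crit}b) applies.

Finally, assume that c) holds while a) and b) fail. The natural modules in c) give each $E\supset F$ a faithful $F$-dependent projective representation $V_E$ over $\bar K$. It remains to pass from projective to linear representations.

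As above, the $\ell$-classical subgroups and their simple quotients form a Kegel cover. By Lemma \ref{support}, it has a member $N\to S$ such that $F$ embeds into $S$ and all nonidentity elements of $F$ have arbitrarily large support. We choose it so that Lemma \ref{small} applies and $n>32c$, where $c=|F|$. The Steinberg module of $S$ is a simple $\bar KS$-module of dimension at least $q^{n^2/8}>q^{4cn}$.

Let $E\supset N$. By Lemmas \ref{const}a) and \ref{small}, all $S$-constituents of $V_E|_N$ have dimension at most $q^{2cn}$. Hence the $S$-constituents of the linear representation $V_E\otimes V_E^*$ of $N$ have dimension at most $q^{4cn}$. So the inflation of the Steinberg module to $N$ is not a composition factor of $V_E\otimes V_E^*$.

A faithful module over a finite-dimensional algebra has every simple module as a composition factor. Thus $\bar KN$ does not act faithfully, that is, $V_E\otimes V_E^*$ is $N$-dependent. On the other hand, every nonidentity element of $E$ acts on it nontrivially. Lemma \ref{crit}b) completes the proof.
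\end{proof}

We finish with a dichotomy which involves all fields at once.

\begin{corollary}
If $G$ has a proper confined subgroup, then $KG$ has a nontrivial ideal for every field $K$. Otherwise there is at most one characteristic in which $KG$ has a nontrivial ideal, and it is positive.
\end{corollary}

\begin{proof}
In view of Proposition \ref{conf} and Theorem \ref{zero}, only uniqueness remains. For linear $G$ it follows from Proposition \ref{lie}. Let $G$ be nonlinear, with nontrivial ideals in characteristics $\ell$ and $\ell'$. Apply Proposition \ref{structure} in both characteristics, with the same $D$ and $E$. We find that every finite subgroup of $G$ lies in a group which is both $\ell$-classical and $\ell'$-classical. By Lemma \ref{const}b), there are arbitrarily large simple groups which are classical in both characteristics. Hence $\ell=\ell'$.
\end{proof}

\end{document}
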